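\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{Def}[thm]{Definition}
\newtheorem{obs}[thm]{Observation}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\paragraph}[1]{\vspace{0.15cm}\noindent{\bf #1}:}

\title{The Space--Approximation Tradeoff for\\ Single-Pass Hypergraph Matching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The local ratio algorithm of Paz and Schwartzman gives a single-pass $(k+\eps)$-approximation for maximum weight matching in $k$-uniform hypergraphs, using $\Ot(n)$ space. Storing the input takes $\Ot(n^k)$ space. We determine the tradeoff between these extremes. With $\Ot(n^{k-s})$ space the best possible ratio is $\Theta(s+\log k)$, and it is $(1\pm o(1))s$ when $s\gg\log k$. In particular, the ratio $k$ is asymptotically optimal, and remains so with $n^{o(k)}$ space.

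The lower bounds rest on a new construction. For every $k\geq 3$ we give $k$-uniform hypergraphs with $n^{k-o(1)}$ edges that decompose into induced matchings of linear size.
\end{abstract}

\section{Introduction and Related Work}

Matching has been a central problem of the semi-streaming model since Feigenbaum et al.~\cite{FKMSZ} introduced the model. For graphs, the best ratio achievable in one pass and near-linear space is now known to be $2$. Much less is known about what a larger memory can achieve, or about edges with more than two endpoints. This paper studies both questions for matching in hypergraphs, also known as $k$-set packing.

\paragraph{Hypergraph Matching in the Streaming Model} The edges of a simple $k$-uniform hypergraph on $n$ vertices arrive in an adversarial order. Each edge $e$ comes with a weight $w_e\in[1,\mathrm{poly}(n)]$. After one pass, a $\rho$-approximation algorithm must output, with probability at least $2/3$, a matching of the input whose weight is at least $1/\rho$ times the optimum. Only the memory is restricted. We fix $k$ and let $n$ grow, and space bounds hide constants that depend on $k$ and on the accuracy parameters. The notation $\Ot$ also hides powers of $\log n$. For $0<s\leq k-1$, let $\rho(k,s)$ be the infimum of the ratios achievable with $\Ot(n^{k-s})$ bits. Thus $s=k-1$ is the semi-streaming model.

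\paragraph{State of the Art} For graphs, Paz and Schwartzman~\cite{PS} gave a $(2+\eps)$-approximation. Ghaffari and Wajc~\cite{GW} explained it through LP duality and reduced its space to $O(n\log n)$ bits. The method gives a $(k+\eps)$-approximation for hypergraphs~\cite{RFPUS}.

Following~\cite{GKK,Kap}, Assadi, Jiang and Xiang~\cite{AJX1,AJX2} recently proved that no semi-streaming algorithm beats $2$ for graphs. These lower bounds use Ruzsa--Szemer\'edi graphs~\cite{RS}, which are unions of edge-disjoint induced matchings. The matchings must have linear size, and the construction of Fischer et al.~\cite{FLNRRS} supplies $n^{\Omega(1/\log\log n)}$ of them. The resulting space bounds are therefore $n^{1+\Omega(1/\log\log n)}$. The dense construction of Alon, Moitra and Sudakov~\cite{AMS} has matchings of sublinear size.

For hypergraphs, an exact solution needs $\Omega(n^k)$ space~\cite{Chitnis}. For constant-factor approximation, the only published lower bounds we know are those inherited from graphs. Bounds that grow with $k$ are known in other settings: about $k/2$ for online algorithms~\cite{TU}, $\Omega(k/\log k)$ for streaming submodular maximization over $k$ matroids~\cite{FNSZ}, and a tight $(1/4+o(1))k$ for polynomial-time offline algorithms~\cite{HM}.

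\paragraph{Our Contribution} We determine $\rho(k,s)$ up to a constant factor for all $s$, and up to a factor $1+o(1)$ when $s\gg\log k$.

\begin{thm}\label{thm:main}
There is an absolute constant $c>0$, and for every $\eps>0$ a constant $C_\eps$, such that for all $k\geq3$ and $0<s\leq k-1$,
\[
\max\{(1-\eps)s-C_\eps,\ c\log k\}\ \leq\ \rho(k,s)\ \leq\ (1+\eps)s+C_\eps\log k .
\]
The algorithm is deterministic and handles weights. The lower bounds hold for randomized algorithms on unweighted $k$-partite hypergraphs.
\end{thm}

So for fixed $\gamma\in(0,1)$ and $k\to\infty$, the optimal ratio in space $\Ot(n^{\gamma k})$ is $(1-\gamma+o(1))k$. In the semi-streaming model it is $(1-o(1))k$, which the local ratio algorithm attains. The bound $(1-\eps)s-C_\eps$ applies even to estimating the size of the optimum.

Polynomial space bounds are possible because dense Ruzsa--Szemer\'edi structures exist as soon as $k\geq 3$. A matching $M$ of a hypergraph is \emph{induced} if no other edge is contained in its vertex set $V(M)$.

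\begin{thm}\label{thm:rs}
Fix $k\geq3$ and $\eps>0$. For infinitely many $N$ there is a $k$-partite $k$-uniform hypergraph with $N$ vertices per part whose edges split into $N^{k-1-o(1)}$ induced matchings, each of size at least $(1/4-\eps)N$.
\end{thm}

The exponent $k-1$ is the largest possible. As one consequence, approximating $3$-dimensional matching within a constant below $10/9$ takes $n^{3-o(1)}$ space. The construction needs a third vertex in each edge and gives nothing new for graphs. We also do not determine the exact ratio for small $k$.

\paragraph{Roadmap} Section~\ref{sec:review} recalls two tools from the lower bounds for graphs. Section~\ref{sec:rs} proves Theorem~\ref{thm:rs} and the $\Omega(\log k)$ bound. Section~\ref{sec:linear} proves the bound that is linear in $s$, and Section~\ref{sec:alg} gives the algorithm. Theorem~\ref{thm:main} is the combination of Theorems~\ref{thm:log}, \ref{thm:linear} and~\ref{thm:alg}.

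\section{Reviewing the Lower Bound Method for Graphs}\label{sec:review}

Both tools in this section are known in essence~\cite{FLNRRS,GKK,Kap,AJX1}. We prove them in the form we need.

\subsection{Hiding Edges Among Decoys}

The hard streams have $P$ rounds. Each round presents $t$ sets of edges. One of them is special, but only later rounds reveal which.

\begin{Def}
Fix constants $P$ and $\alpha>\alpha'>0$. A \underline{hiding scheme} with $t$ indices and scale $N$ consists of a set $\cZ$ of size $t$, edge sets $E_i(z_{<i},b)$ for $i\in[P]$, $z_{<i}\in\cZ^{i-1}$ and $b\in\cZ$, and edge sets $E_{\rm end}(z)$ for $z\in\cZ^P$. For each $z\in\cZ^P$, the corresponding $Pt+1$ sets are pairwise disjoint. The edges of the sets $E_i(z_{<i},z_i)$ are \underline{special}, and those of $E_i(z_{<i},b)$ with $b\neq z_i$ are \underline{decoys}. For each $z$ we require the following.
\begin{enumerate}
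\item[(i)] The special edges together with $E_{\rm end}(z)$ contain a matching of size at least $\alpha N$.
\item[(ii)] The decoys together with $E_{\rm end}(z)$ contain no matching larger than $\alpha' N$.
\end{enumerate}
\end{Def}

\begin{lem}\label{lem:hide}
Fix $\rho<\alpha/\alpha'$ and consider hiding schemes with $N\to\infty$. A single-pass $\rho$-approximation algorithm on their vertex sets needs $\Omega(tN)$ bits. Estimating the maximum matching size within a factor $\rho$ needs $\Omega(t)$ bits.
\end{lem}

\begin{proof}
Choose $z\in\cZ^P$ uniformly. For each $(i,b)$, let an independent random string $Y_{i,b}$ specify which edges of $E_i(z_{<i},b)$ are present. Stream the present edges round by round, in an order that in round $i$ does not depend on $z_{\geq i}$. Then stream $E_{\rm end}(z)$.

Suppose the algorithm has $S$ bits. Let $\Pi_i$ be its state after round $i$, and let $Y^*=(Y_{i,z_i})_{i\in[P]}$. We condition on the algorithm's random bits throughout. Given $z$ and $\Pi_{<i}$, the state $\Pi_i$ is a function of the strings of round $i$, and these are independent of all other strings. Moreover, $\Pi_{\leq i}$ and the strings are independent of $z_{\geq i}$. By the chain rule, and by independence over $b$,
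\begin{equation}\label{eq:info}
I(Y^*;\Pi\mid z)=\sum_{i=1}^P\frac1t\sum_{b\in\cZ}I(Y_{i,b};\Pi_i\mid \Pi_{<i},z_{<i})\leq \frac{PS}{t}.
\end{equation}
The output is determined by $(\Pi,z)$.

For the first claim, let each edge be present independently with probability $1-\gamma$, where $\gamma>0$ satisfies $(1-2\gamma)\alpha>\rho(\alpha'+\gamma)$. By (i), the optimum is at least $(1-2\gamma)\alpha N$ with probability $1-o(1)$. By (ii), with probability at least $1/2$ the output then contains at least $\gamma N$ special edges, all present.

Fix a value of $(\Pi,z)$ whose output has that many special edges, and let $p$ be the conditional probability that they are all present. The prior probability of this event is at most $2^{-\gamma^2N}$. So the conditional law of $Y^*$ has relative entropy at least $p\gamma^2N-1$ from its prior. Averaging and using \eqref{eq:info} gives $PS/t\geq\gamma^2N/2-1$.

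For the second claim, let $Y_{i,b}$ be one fair bit that decides whether the whole set is present. An estimator distinguishes $Y^*=(1,\dots,1)$ from $Y^*=(0,\dots,0)$, and each has probability $2^{-P}$. Hence the left side of \eqref{eq:info} is $\Omega(1)$.
\end{proof}

\subsection{Labels That Only One Index Can Change}

The next lemma is a version of the extended Ruzsa--Szemer\'edi graphs of~\cite{AJX1}, which build on~\cite{FLNRRS,GKK}.

\begin{lem}\label{lem:labels}
Fix $\eta>0$ and a finite group $\Gamma=\mathbb{Z}_Q^U$. For every large finite set $\cF$ there is a set $\Sigma$ with $\log|\Sigma|=O(\log|\cF|\log\log|\cF|)$ and the following structure. Each $f\in\cF$ has a labeling $\ell_f:\Sigma\to\Gamma$ that takes all values equally often, permutations $\pi_{f,\delta}$ of $\Sigma$ for $\delta\in\Gamma$, and at least $(1-\eta)|\Sigma|$ elements called $f$-\underline{safe}, such that
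\begin{enumerate}
\item[(a)] $\ell_f(\pi_{f,\delta}\,\sigma)=\ell_f(\sigma)+\delta$ for all $\sigma$ and $\delta$;
\item[(b)] $\ell_f(\pi_{f',\delta}\,\sigma)=\ell_f(\sigma)$ for all $\delta$, whenever $f'\neq f$ and $\sigma$ is $f$-safe.
\end{enumerate}
\end{lem}

\begin{proof}
It suffices to treat $\Gamma=\mathbb{Z}_Q$, since we can take a product of $|U|$ copies with parameter $\eta/|U|$. By the Gilbert--Varshamov bound, there are $|\cF|$ words of length $L=O(\log|\cF|)$ over a constant alphabet $[q]$, any two of which agree in at most $\eta L/Q$ positions. Let $D_f\subseteq[L]\times[q]$ be the graph of the word of $f$. Put $\Sigma=\mathbb{Z}_{QL}^{[L]\times[q]}$.

Let $g_f(\sigma)\in\{0,\dots,QL-1\}$ be the sum of $\sigma$ over $D_f$ modulo $QL$, and set $\ell_f(\sigma)=\lfloor g_f(\sigma)/L\rfloor$. Call $\sigma$ safe for $f$ if $g_f(\sigma)\bmod L<(1-\eta)L$. For $\delta\in\{0,\dots,Q-1\}$, let $\pi_{f,\delta}$ add $\delta$ to every coordinate in $D_f$. The function $g_f$ takes all values equally often. The map $\pi_{f,\delta}$ adds exactly $\delta L$ to it, while for $f'\neq f$ the map $\pi_{f',\delta}$ adds between $0$ and $\eta L$. All claims follow.
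\end{proof}

\section{Dense Ruzsa--Szemer\'edi Hypergraphs}\label{sec:rs}

The factor $\log\log|\cF|$ in Lemma~\ref{lem:labels} is the source of the exponent $1/\log\log n$. We make it harmless by applying the lemma only to a short fingerprint of the index.

\subsection{Short Fingerprints}

Let $d\to\infty$, $R=\lceil d^{1/8}\rceil$, $K=\lceil\log^3d\rceil$ and $X=\mathbb{Z}_{KR}^d$. We represent $x\in X$ as the integer vector $Ru+v$, where $u\in\{0,\dots,K-1\}^d$ is the \emph{top} of $x$ and $v\in\{0,\dots,R-1\}^d$. When we add $b\in\{0,\dots,R-1\}^d$ to $x$, only the coordinates in $J(u)=\{j:u_j=K-1\}$ can wrap around. The \emph{fingerprint} $b|_u$ lists the entries of $b$ at the first $\lfloor 2d/K\rfloor$ positions of $J(u)$, padded with zeros if $J(u)$ is smaller.

The next lemma says that, outside a small exceptional set, the fingerprint identifies $b$. Its use of a sphere comes from~\cite{Behrend,AMS}.

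\begin{lem}\label{lem:carry}
There is a set $Z\subseteq\{0,\dots,R-1\}^d$ of size $|X|^{1-o(1)}$, and for each $z\in Z$ there are sets $A_z,B_z\subseteq X$ of size $(1-o(1))|X|$, with the following property. If $x\in A_z$ has top $u$, and $b\in Z$ satisfies $x+b\in B_z$ and $b|_u=z|_u$, then $b=z$.
\end{lem}

\begin{proof}
Some sphere centered at the origin contains at least $R^d/(dR^2)$ points of $\{0,\dots,R-1\}^d$. An integer vector of squared length at most $d$ has $\ell_1$ norm at most $d$, so there are at most $2^d\binom{2d}{d}\leq 8^d$ such vectors. We can therefore greedily choose a subset $Z$ of the sphere with pairwise squared distances above $d$ and $|Z|\geq R^d/(8^ddR^2)=|X|^{1-o(1)}$.

Let $B_z$ consist of those $y\in X$ for which the integer inner product $\langle y,z\rangle$ is within $d/5$ of its mean over $X$. The variance is at most $K^2R^4d=o(d^2)$, so $|B_z|=(1-o(1))|X|$. Let $A_z$ consist of those $x$ with $x+z\in B_z$ and $|J(u)|\leq 2d/K$. As $|J(u)|$ is binomial with mean $d/K$, also $|A_z|=(1-o(1))|X|$.

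Given $x$ and $b$ as in the statement, let $y$ and $y^*$ be the integer representatives of $x+b$ and $x+z$. On $J(u)$ the vectors $b$ and $z$ agree, and outside $J(u)$ nothing wraps around. Hence $y^*-y=z-b$ over the integers. Since $b$ and $z$ have equal length and $y,y^*\in B_z$,
\[
\|z-b\|^2=2\langle z-b,z\rangle=2\langle y^*-y,z\rangle\leq 4d/5 .
\]
So $b=z$.
\end{proof}

From now on, $\cF$ is the set of tuples of at most $k$ fingerprints, and $\Sigma$ is given by Lemma~\ref{lem:labels}. Since $\log|\cF|=O(d/\log^2d)$, we have the following.

\begin{obs}\label{obs:small}
Both $|\Sigma|$ and the number $K^d$ of tops are $|X|^{o(1)}$.
\end{obs}

Each of our hypergraphs will have $|X|^{1+o(1)}$ vertices. Increasing $d$ by one changes $\log|X|$ by a factor $1+o(1)$, so adding isolated vertices extends our space bounds to all large $n$.

We can now say why an edge needs three vertices. Two vertices that both record $u$ can compare $b|_u$ with $z|_u$ through Lemma~\ref{lem:labels}. The vertex that records $x+b$ cannot also record $u$, because for fixed $b$ only a vanishing fraction of the pairs $(u,x+b)$ occur. Since $x+b$ by itself is uniform, a third vertex can hold it.

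\subsection{The Construction}\label{sec:construction}

\begin{proof}[Proof of Theorem~\ref{thm:rs}]
Use Lemma~\ref{lem:labels} with $\Gamma=\mathbb{Z}_2$ and $\eta=\eps/3$. The first part $\Omega$ consists of all tuples $\omega=(u,u',v,\sigma,\sigma')$, where $u,u'$ are tops, $v\in\{0,\dots,R-1\}^d$ and $\sigma,\sigma'\in\Sigma$. Write $x=Ru+v$ and $x'=Ru'+v$. Every other part is a copy of $X\times\{0,\dots,K-1\}^d\times\Sigma^2$. All parts have the same size $N=|X|^{1+o(1)}$.

Split the positions $\{2,\dots,k\}$ into nonempty sets $\cL$ and $\cR$. For $b=(b_2,\dots,b_k)\in Z^{k-1}$ define
\[
f(b,u)=(b_p|_u)_{p\in\cR},\qquad f'(b,u')=(b_p|_{u'})_{p\in\cL}.
\]
The edge $e(\omega,b)$ consists of $\omega$ and, in part $p$, the vertex
\begin{equation}\label{eq:edge}
\big(x'+b_p,\ u,\ \pi_{f(b,u),1}\,\sigma,\ \sigma'\big)\ \text{ if }p\in\cL,\qquad
\big(x+b_p,\ u',\ \sigma,\ \pi_{f'(b,u'),1}\,\sigma'\big)\ \text{ if }p\in\cR .
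\end{equation}
Given $b$, each of these vertices determines $\omega$. So the edges with a fixed $b$ form a perfect matching. An edge also determines $b$.

For $z\in Z^{k-1}$, call $\omega$ \emph{good for $z$} if $x\in A_{z_p}$ for all $p\in\cR$, $x'\in A_{z_p}$ for all $p\in\cL$, $\sigma$ is $f(z,u)$-safe, and $\sigma'$ is $f'(z,u')$-safe. Let $M_z$ consist of the edges $e(\omega,z)$ with $\omega$ good for $z$ and $\ell_{f(z,u)}(\sigma)=\ell_{f'(z,u')}(\sigma')=0$. Then $|M_z|\geq(1/4-2\eta-o(1))N$. Our hypergraph is the union of these $N^{k-1-o(1)}$ matchings.

To see that $M_z$ is induced, suppose $e(\omega,b)\subseteq V(M_z)$. Then $\omega$ is good for $z$, and both its labels are $0$. By Lemma~\ref{lem:labels}(a), every vertex $(y,u,\tilde\sigma,\sigma')$ of $V(M_z)$ in a part of $\cL$ has $\ell_{f(z,u)}(\tilde\sigma)=1$. So $\pi_{f(b,u),1}$ changes the label of $\sigma$, and Lemma~\ref{lem:labels}(b) gives $f(b,u)=f(z,u)$. For $p\in\cR$, every vertex of $V(M_z)$ in part $p$ has its first entry in $B_{z_p}$. Hence $x+b_p\in B_{z_p}$, and Lemma~\ref{lem:carry} gives $b_p=z_p$. The symmetric argument handles $p\in\cL$. Thus $b=z$.
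\end{proof}

\begin{cor}
For $k\geq3$, every constant ratio below $1+\frac1{3k}$ requires $n^{k-o(1)}$ bits.
\end{cor}

\begin{proof}
Trim the matchings to a common size $\mu\geq(1/4-\eps)N$. Use one round, with $E_1(b)=M_b$. Let $E_{\rm end}(z)$ contain, for each vertex outside $V(M_z)$, an edge through it and $k-1$ new vertices. These edges extend $M_z$ to a matching of size $\mu+k(N-\mu)$. Every other edge contains one of the $k(N-\mu)$ original vertices outside $V(M_z)$. Apply Lemma~\ref{lem:hide} with $\eps$ small.
\end{proof}

\subsection{The Logarithmic Bound}

\begin{thm}\label{thm:log}
Let $T=\lfloor\log_2(k-1)\rfloor-1$. Every constant ratio below $T/8$ requires $n^{k-o(1)}$ bits.
\end{thm}

\begin{proof}
We may assume $T>8$. We run the previous construction for $T$ rounds, with $\cZ=Z^{k-1}$ and $E_{\rm end}=\emptyset$. Now $\sigma$ and $\sigma'$ are $T$-tuples over $\Sigma$, and $N=|\Omega|$ is still $|X|^{1+o(1)}$. Choose $\cL$ and $\cR$ of size at least $2^T$, and in each of them name $2^T$ positions by the strings $a\in\{0,1\}^T$. Every part has a private copy for each round. Every named part also has one shared copy.

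We describe $\cL$. The definitions for $\cR$ are symmetric, with $u',\sigma',f'$ in place of $u,\sigma,f$. Given $z\in\cZ^T$, the \emph{string} of a vertex with entries $u$ and $\sigma$ is $(\ell_{f(z_j,u)}(\sigma_j))_{j\in[T]}$. The set $E_i(z_{<i},b)$ has one edge for each $\omega$. It is given by \eqref{eq:edge}, with two changes.
\begin{itemize}
\item At the position named $a$, the tuple $\sigma$ is changed only by applying $\pi_{f(b,u),1-a_i}$ to $\sigma_i$. At unnamed positions it is unchanged.
\item The vertex at the position named $a$ comes from the shared copy if $a$ agrees with the string of $\omega$ on the first $i-1$ bits. All other vertices, including $\omega$, come from the copies private to round $i$.
\end{itemize}

For (i), take in each round $i$ the $N/4$ special edges for which both strings of $\omega$ have $i$-th bit $0$. They are disjoint within a round. If such an edge uses a shared vertex at the position named $a$, then the string of that vertex first differs from $a$ at bit $i$. So different rounds use different vertices, and $\alpha=T/4$.

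For (ii), mark each shared vertex whose string equals the name of its position. This marks $2N$ vertices. For each round $i$, also mark the vertices $\omega$ of that round that are not good for $z_i$, and all vertices at a position $p\geq 2$ whose first entry is outside $B_{z_{i,p}}$. This marks at most $(2T\eta+o(1))N$ more.

Consider a decoy of round $i$ with no mark of the second kind. Some $b_p$ differs from $z_{i,p}$, say with $p\in\cR$. By Lemma~\ref{lem:carry}, $f(b,u)\neq f(z_i,u)$. So all its vertices in $\cL$ have the same string $a$ as $\omega$, and its vertex at the position named $a$ is shared and marked. Thus every decoy contains a marked vertex, and we can take $\alpha'=2+3T\eta$. Apply Lemma~\ref{lem:hide} with $\eta$ small.
\end{proof}

\section{The Linear Lower Bound}\label{sec:linear}

In Theorem~\ref{thm:log} the decoys have a small vertex cover. For a larger gap we group most decoys into intersecting families. Each family contributes one edge to a matching of decoys, where the optimum gains $P$ special edges. The aim is to do this with about $P$ vertices per edge, and to spend the remaining vertices on making $t$ large.

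\subsection{Intersecting Families}

We begin with a version of an encoding of Hajiaghayi and Mittal~\cite[Section~1.3]{HM}, who used it to prove NP-hardness.

\begin{lem}\label{lem:design}
Fix an integer $r\geq1$ and $\eps>0$, and let $D$ be large. There are a set $\mathcal{A}$ of size at least $D^{r/2}$, an integer $\beta\leq(1+\eps)D$, and transversals $S(g,a)$ of a $\beta$-partite ground set, for $g\in[D]$ and $a\in\mathcal{A}$, such that $S(g,a)$ and $S(g',a')$ are disjoint exactly when $a=a'$ and $g\neq g'$.
\end{lem}

\begin{proof}
By the prime number theorem, there is a prime $p$ such that $q=p^r$ satisfies $D\leq q^2\leq(1+o(1))D$. Identify $[D]$ with a subset of $\F_q^2$, and put $\mathcal{A}=\F_q^r$. Let $\Tr:\F_q\to\F_p$ be the trace, let $\omega_1,\dots,\omega_r$ be a basis of $\F_q$ over $\F_p$, and put $h_a(x)=\sum_i\Tr(a_ix)\,\omega_i$. Let $\Phi$ consist of the additive maps from $\mathcal{A}$ to $\F_q^2$ given by
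\[
a\mapsto c\,h_a(x)\cdot(1,x),\qquad a\mapsto c\cdot\big(a_i,\ \Tr(\omega_ja_i)\,y\big),\qquad a\mapsto(0,c\,a_i),
\]
for $c,x\in\F_q$, $y\in\ker\Tr$ and $i,j\in[r]$. Then $\beta=|\Phi|\leq q^2+r^2q^2/p+rq\leq(1+\eps)D$.

We claim that $\{\varphi(a):\varphi\in\Phi\}=\F_q^2$ for every $a\neq0$. Fix $i$ with $a_i\neq0$. Maps of the third type give all multiples of $(0,1)$. If $h_a(x)\neq0$, maps of the first type give all multiples of $(1,x)$. If $h_a(x)=0$, then $\Tr(a_ix)=0$. Choose $j$ with $\Tr(\omega_ja_i)\neq0$ and set $y=a_ix/\Tr(\omega_ja_i)\in\ker\Tr$. Maps of the second type then give all multiples of $(a_i,a_ix)$, and hence of $(1,x)$. This proves the claim.

Let $S(g,a)=\{(\varphi,\,g+\varphi(a)):\varphi\in\Phi\}$. Two such sets meet exactly when $\varphi(a-a')=g'-g$ for some $\varphi\in\Phi$, and the lemma follows.
\end{proof}

We would like to reveal one new coordinate of $a$ in each of $P$ rounds. This would need exponentially many values of $a$, and Lemma~\ref{lem:design} gives only polynomially many. We therefore apply it along a tree of constant degree. The sizes at successive levels decrease geometrically.

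\begin{lem}\label{lem:tree}
Fix $\eps>0$, let $P$ be large, and put $Q=P^2$. There is a rooted tree with leaves $1,\dots,P$, all at the same depth $h\leq\lceil\log_2P\rceil$, with the following property. Let $U$ be its set of non-root nodes, let $\max I$ be the last leaf below the node $I$, and let $U_i\subseteq U$ consist of the $h$ nodes on the path to leaf $i$. There are $\beta\leq(1+\eps)P$ and transversals $T(i,\xi)$ of a $\beta$-partite ground set, for $i\in[P]$ and $\xi\in\mathbb{Z}_Q^U$, such that
\begin{enumerate}
\item[(a)] for each $\xi$, the sets $T(1,\xi),\dots,T(P,\xi)$ are pairwise disjoint;
\item[(b)] $T(i,\xi')$ and $T(i,\xi'')$ always meet;
\item[(c)] if $i<j$, and $\xi'[I]\neq\xi''[I]$ for all $I\in U_i$ with $\max I<j$, then $T(i,\xi')$ and $T(j,\xi'')$ meet.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Delta\geq2$ be a constant, large in terms of $\eps$. Starting from $[P]$, split each interval into at most $\Delta$ nonempty intervals as evenly as possible, for $h=\lceil\log_\Delta P\rceil$ levels. A node at depth $l$ has at most $\lceil P/\Delta^l\rceil$ leaves.

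Give each node at depth $l<h$ its own copy of the system of Lemma~\ref{lem:design}, with $r=8\Delta$, accuracy $\eps/2$, and $D=\lceil P/\Delta^l\rceil+\lceil\sqrt P\,\rceil$. Then $|\mathcal{A}|\geq Q^\Delta$, so the values of $\xi$ on the children of the node can be encoded injectively as an element $a\in\mathcal{A}$. Let $T(i,\xi)$ be the union, over the internal nodes above $i$, of the sets $S(g,a)$, where $g$ is the rank of $i$ among the leaves of that node. Nodes of equal depth use the same parts. For large $\Delta$ and $P$, the number of parts is
\[
\beta\leq(1+\eps/2)\Big(\frac{\Delta}{\Delta-1}P+h(\sqrt P+2)\Big)\leq(1+\eps)P .
\]

For (a), two distinct leaves have the same $a$ and different ranks at each common ancestor. For (b), the ranks at the root are equal. For (c), consider the lowest common ancestor of $i$ and $j$. Its child $I\in U_i$ has $\max I<j$, so the two values of $a$ at this ancestor differ.
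\end{proof}

\subsection{The Hard Stream}

\begin{thm}\label{thm:linear}
For every $\eps>0$ there is $s_0$ such that, for all $s_0\leq s\leq k-1$, no single-pass algorithm with $\Ot(n^{k-s})$ bits has ratio $(1-2\eps)s$. This holds even for estimating the maximum matching size.
\end{thm}

We first describe the hiding scheme. Put $P=\lfloor(s-2)/(1+\eps)\rfloor$ and apply Lemma~\ref{lem:tree}, so that $\beta\leq s-2$. Let $m=k-\beta-1$, $\cZ=Z^m$ and $E_{\rm end}=\emptyset$. Use Lemma~\ref{lem:labels} with $\Gamma=\mathbb{Z}_Q^U$ and $\eta=P^{-3}$. For $b\in\cZ$ and $x\in X$ with top $u$, write $f(b,x)=(b_p|_u)_{p\in[m]}$.

\paragraph{Vertices} A \emph{cluster} is a triple $(x,\sigma,\delta)\in X\times\Sigma^P\times\Gamma$. There are $N=|X|^{1+o(1)}$ clusters, and each has its own copy of the ground set of Lemma~\ref{lem:tree}. In addition, each round has $m+1$ private copies of $X\times\Sigma^P\times\Gamma$. The vertices of one copy are \emph{partners}, and those of the other $m$ copies are \emph{guards}. In total there are $\Theta(N)$ vertices.

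\paragraph{Secrets} Given $z\in\cZ^P$, let $\lambda_j(x,\sigma)=\ell_{f(z_j,x)}(\sigma_j)\in\Gamma$. The \emph{secret} $\xi\in\Gamma$ of the cluster $(x,\sigma,\delta)$ is given by
\[
\xi[I]=\sum_{j\leq\max I}\lambda_j(x,\sigma)[I].
\]
We also define $\tau_i(x,\sigma)\in\Gamma$ by
\[
\tau_i(x,\sigma)[I]=\lambda_i(x,\sigma)[I]+\sum_{i<j\leq\max I}\lambda_j(x,\sigma)[I].
\]
When $\max I\geq i$, this is the part of $\xi[I]$ that is still unknown in round $i$. For $a\in\Gamma$, the \emph{guess} $\xi^{i,a}$ of the cluster is
\[
\xi^{i,a}[I]=\begin{cases}\xi[I]&\text{if }\max I<i,\\ a[I]+\sum_{j<i}\lambda_j(x,\sigma)[I]&\text{if }\max I\geq i.\end{cases}
\]
It depends on $z$ only through $z_{<i}$, and
\begin{equation}\label{eq:guess}
\xi^{i,a}[I]-\xi[I]=a[I]-\tau_i(x,\sigma)[I]\qquad\text{whenever }\max I\geq i .
\end{equation}

\paragraph{Edges} The set $E_i(z_{<i},b)$ has one edge for each cluster $(x,\sigma,\delta)$ and each $a\in\Gamma$. It consists of
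\begin{itemize}
\item the set $T(i,\xi^{i,a})$ in the ground set of the cluster;
\item the partner $(x,\tilde\sigma,a)$ of round $i$, where $\tilde\sigma$ is $\sigma$ with $\sigma_i$ replaced by $\pi_{f(b,x),\delta}\,\sigma_i$;
\item for each $p\in[m]$, the guard $(x+b_p,\sigma,\delta)$ in the $p$-th guard copy of round $i$.
\end{itemize}
The hypergraph is $k$-partite, and an edge determines its round, its cluster, $a$ and $b$. As in~\cite{AJX1}, each round acts on its own coordinate of $\sigma$ and preserves the others.

\begin{lem}\label{lem:opt}
The special edges contain a matching of size $PN$.
\end{lem}

\begin{proof}
For each cluster and each round $i$, take the special edge with $a=\tau_i(x,\sigma)$. By \eqref{eq:guess} its guess is $\xi$. So by Lemma~\ref{lem:tree}(a), these edges are disjoint inside each ground set. Within a round, each guard determines the cluster. So does the partner $(x,\tilde\sigma,a)$. Indeed, Lemma~\ref{lem:labels}(a) gives $\tau_i(x,\tilde\sigma)=a+\delta$, which determines $\delta$, and then $\sigma_i$ is recovered by inverting $\pi_{f(z_i,x),\delta}$.
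\end{proof}

\begin{lem}\label{lem:decoys}
For large $d$, every matching of decoys has size at most $(1+(h+2)/P)N$.
\end{lem}

\begin{proof}
Mark a partner $(x,\tilde\sigma,a)$ of round $i$ if $a[I]=\tau_i(x,\tilde\sigma)[I]$ for some $I\in U_i$. For fixed $(x,\tilde\sigma)$, at most an $h/Q$ fraction of the values $a$ are marked. So at most $hN/P$ partners are marked over all rounds. Mark a guard in the $p$-th copy of round $i$ if its first entry is outside $B_{z_{i,p}}$. This marks $o(N)$ guards.

Call a cluster \emph{bad} if, for some $i$, the entry $\sigma_i$ is not $f(z_i,x)$-safe or $x\notin A_{z_{i,p}}$ for some $p$. There are at most $(P\eta+o(1))N$ bad clusters. By Lemma~\ref{lem:tree}(b), a matching has at most $P$ edges in any cluster. So it has at most $(1/P+o(1))N$ edges in bad clusters.

It remains to show that, in a cluster that is not bad, any two decoys without marked vertices intersect. Consider such a decoy of round $i$. Since $b\neq z_i$ and its guards are unmarked, Lemma~\ref{lem:carry} gives $f(b,x)\neq f(z_i,x)$. Lemma~\ref{lem:labels}(b) then gives $\tau_i(x,\tilde\sigma)=\tau_i(x,\sigma)$. Since its partner is unmarked, \eqref{eq:guess} shows that its guess differs from $\xi$ at every $I\in U_i$. The guess of an edge of round $j>i$ equals $\xi$ at every $I$ with $\max I<j$. So the two edges intersect, by Lemma~\ref{lem:tree}(c). Two edges of the same round intersect by Lemma~\ref{lem:tree}(b).
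\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
By Lemmas~\ref{lem:opt} and~\ref{lem:decoys}, we have a hiding scheme with $\alpha/\alpha'\geq P-h-2$. This exceeds $(1-2\eps)s$ for large $s$. The scheme has $t=n^{m-o(1)}$ indices, and $m\geq k-s+1$. Lemma~\ref{lem:hide} completes the proof.
\end{proof}

\section{Improved Algorithm}\label{sec:alg}

The local ratio algorithm~\cite{PS,GW} raises the dual variables of all $k$ vertices of each edge that it stacks, and this is why it loses a factor $k$. With more memory we can wait until many uncovered edges have accumulated. Among them there is a family that shares a \emph{core} of at most about $s$ vertices and is well spread outside the core. We stack the whole family and apply the local ratio step to the core alone. The other vertices are handled by exponential prices, as in online packing~\cite{BN}, at a cost of only $O(\log k)$.

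\begin{thm}\label{thm:alg}
For every $\eps>0$ and $0<s\leq k-1$, there is a deterministic single-pass algorithm with $\Ot(n^{k-s})$ bits and ratio $(1+O(\eps))s+O_\eps(\log k)$. The constants in the ratio do not depend on $k$ or $s$.
\end{thm}

We assume that $r=1/\eps\geq10$ is an integer, and that $n$ is large in terms of $k$ and $\eps$. For smaller $n$ we store the input.

\paragraph{Bounding the Weights} We use a standard reduction (see~\cite{GP}). Let $B=\lceil2k/\eps\rceil$, and let the level of $e$ be $\lfloor\log_Bw_e\rfloor$. For each residue modulo $r$, deleting the levels with that residue splits the remaining levels into runs of consecutive levels. For some residue, the deletion loses at most an $\eps$ fraction of the optimum. Given one matching per run, merge them greedily from the heaviest run down. A kept edge $e$ excludes edges of total weight at most $kw_e(B^{-1}+B^{-2}+\cdots)\leq\eps w_e$.

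It therefore suffices to handle each of the $O(\log n)$ runs, over all residues, in parallel. After scaling and rounding down to powers of $1+\eps$, we may assume that the weights lie in $[1,\Lambda]$, where $\Lambda=B^r$, and take at most $c=c(k,\eps)$ values. The total loss is a factor $1+O(\eps)$.

\paragraph{The Algorithm} Put $\lambda=\eps^r/(16r)$ and $\kappa=\ln(2k\Lambda)/\lambda=O_\eps(\log k)$. Each vertex $v$ has a potential $\phi_v$, a load $L_v$, and a price $p_v=(e^{\kappa L_v}-1)/k$. An edge $e$ is \emph{covered} if
\[
(1+\eps)\sum_{v\in e}(\phi_v+p_v)\geq w_e .
\]
The pseudocode is Algorithm~\ref{alg:main}. The choice of the core in Line~\ref{line:core} is the usual way to find a spread family~\cite{ALWZ,KZ}. When $s=k-1$, every family is a single edge, and the updates are those of Paz and Schwartzman.

\begin{algorithm}[h]
\caption{Local Ratio on Cores}\label{alg:main}
\begin{algorithmic}[1]
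\State start with an empty stack, an empty buffer $\cB_w$ for each weight $w$, and $\phi_v=L_v=0$ for all $v$
\For{each arriving edge $e$, of weight $w$}
\State add $e$ to $\cB_w$, and delete all covered edges from $\cB_w$
\If{$|\cB_w|\geq n^{k-s-1}$}
\State choose a vertex set $C$ that maximizes $n^{\eps|C|}\cdot|\{e'\in\cB_w:C\subseteq e'\}|$\label{line:core}
\State $F\gets\{e'\in\cB_w:C\subseteq e'\}$
\State remove $F$ from $\cB_w$ and push it, with core $C_F=C$ and weight $w_F=w$
\State $w'_F\gets w-\sum_{v\in C}\phi_v$
\State $\phi_v\gets\phi_v+w'_F$ for all $v\in C$
\State $L_v\gets L_v+|\{e'\in F:v\in e'\}|/|F|$ for all $v\notin C$
\EndIf
\EndFor
\State \Return a maximum weight matching $M$ among the edges in the stack and the buffers
\end{algorithmic}
\end{algorithm}

\subsection{Duality-based Analysis}

\begin{obs}\label{obs:family}
Every stacked family $F$ has $|C_F|\leq(s+1)/(1-\eps)$ and $w'_F\geq\eps w_F/2$. Every set $A$ disjoint from $C_F$ lies in at most an $n^{-\eps|A|}$ fraction of the edges of $F$. All loads are at most $2\lambda$.
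\end{obs}

\begin{proof}
Comparing $C_F$ with $\emptyset$ in Line~\ref{line:core} gives $n^{k-|C_F|}\geq|F|\geq n^{k-s-1-\eps|C_F|}$, which bounds $|C_F|$. Comparing $C_F$ with $C_F\cup A$ gives the claim about $A$. The edges of $F$ are uncovered when $F$ is chosen, so $w'_F\geq w_F-w_F/(1+\eps)\geq\eps w_F/2$. For the same reason, their vertices have $p_v<\Lambda$, and hence $L_v<\lambda$. The update adds at most $n^{-\eps}\leq\lambda$ to a load.
\end{proof}

This also bounds the space. A family with a nonempty core raises some potential by at least $\eps/2$, and potentials never exceed $\Lambda$. A family with an empty core raises the total load by $k$. So there are $O(n)$ families, each with at most $\lceil n^{k-s-1}\rceil$ edges. Potentials and loads can be recomputed from the stack. The total is $\Ot(n^{k-s})$ bits.

\begin{lem}\label{lem:dual}
Let $G=\sum_Fw'_F$. Every matching $M^*$ of the input satisfies
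\[
w(M^*)\leq w(M)+(1+\eps)\Big(\frac{s+1}{1-\eps}+\frac{8\kappa}{\eps}\Big)G .
\]
\end{lem}

\begin{proof}
The stored edges of $M^*$ weigh at most $w(M)$. The others are covered at the end, because potentials and prices only increase. So they weigh at most $(1+\eps)\sum_v(\phi_v+p_v)$.

Pushing $F$ raises $\sum_v\phi_v$ by $|C_F|w'_F$. If it raises $L_v$ by $\mu_v\leq n^{-\eps}$, then it raises $p_v$ by $(p_v+1/k)(e^{\kappa\mu_v}-1)\leq2\kappa\mu_v(p_v+1/k)$. Since the edges of $F$ are uncovered, the total increase of the prices is at most
\[
\frac{2\kappa}{|F|}\sum_{e\in F}\sum_{v\in e}\Big(p_v+\frac1k\Big)\leq2\kappa(w_F+1)\leq\frac{8\kappa}{\eps}\,w'_F .
\]
Summing over $F$ and using Observation~\ref{obs:family} proves the lemma.
\end{proof}

The next lemma is the unwinding argument of~\cite{PS,GW}, applied to the cores.

\begin{lem}\label{lem:unwind}
There is a set $\mathcal{S}$ of stacked families with pairwise disjoint cores and $\sum_{F\in\mathcal{S}}w_F\geq G$.
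\end{lem}

\begin{proof}
Scan the stack from the top, and select a family if its core is disjoint from the cores selected so far. By the definition of $w'_F$, the weight $w_F$ is at least $w'_F$ plus the sum of $w'_{F'}$ over the earlier families $F'$ whose cores meet $C_F$. The core of each unselected family meets the core of a later, selected one. So every term of $G$ is counted.
\end{proof}

\subsection{Choosing Disjoint Edges}

It remains to choose one edge from most families in $\mathcal{S}$, so that the chosen edges are disjoint. Independent choices would need loads of order $1/k$, whereas $\lambda$ does not depend on $k$. We use the following form of the Frankl--R\"odl--Pippenger theorem.

\begin{thm}[see Kahn~\cite{Kahn}]\label{thm:kahn}
For all $k'$ and $\eps>0$ there is $\zeta>0$ with the following property. Let $y$ be a fractional matching of a hypergraph whose edges have size at most $k'$. If $\sum_{e\ni u,v}y_e\leq\zeta$ for all distinct vertices $u,v$, then there is a matching of size at least $(1-\eps)\sum_ey_e$.
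\end{thm}

Our families may violate the condition on pairs. However, outside the cores, the violating pairs form only small pieces within a typical edge. We select disjoint pieces at random and treat each as a single vertex.

\begin{lem}\label{lem:round}
The families in $\mathcal{S}$ contain a matching of weight at least $(1-7\eps)Y$, where $Y=\sum_{F\in\mathcal{S}}w_F$.
\end{lem}

\begin{proof}
For $e\in F\in\mathcal{S}$, put $y_e=1/|F|$ and call $e\setminus C_F$ the \emph{petal} of $e$. Then $\sum_ew_ey_e=Y$. The \emph{mass} of a vertex set is the sum of $y_e$ over the edges whose petal contains it. Every vertex has mass at most $2\lambda$.

\paragraph{Pieces} Fix $1=\delta_0>\delta_1>\dots>\delta_{rk^2}$, where each $\delta_{j+1}$ is small enough in terms of $\delta_j$, $k$ and $\eps$ for the estimates below. A petal has fewer than $k^2$ pairs. So for some $j$, the edges whose petal has a pair of mass in $(\delta_{j+1},\delta_j]$ contribute at most $\eps Y$ to $\sum_ew_ey_e$. Discard these edges, and write $\delta=\delta_j$ and $\delta'=\delta_{j+1}$. The positive constants $D_0,D_1,q_0$ below depend only on $k$, $\eps$ and $\delta$.

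Let $H$ be the graph of the pairs whose original mass exceeds $\delta$. Its degrees are at most $k/\delta$, so each vertex lies in at most $D_0$ connected sets of size at most $r+1$. By Observation~\ref{obs:family}, in each family the fraction of petals that contain a connected set of size $r+1$ is at most $nD_0\,n^{-\eps(r+1)}=D_0n^{-\eps}\leq\eps$. Discard these edges too. The remaining edges contribute at least $(1-2\eps)Y$.

The \emph{pieces} of a remaining edge are the components of the subgraph of $H$ induced by its petal. They have size at most $r$. Two vertices in different pieces of one edge form a pair of mass at most $\delta'$.

Define a new hypergraph. Its \emph{nodes} are the families in $\mathcal{S}$, and the pairs $(A,w)$ such that $A$ is a piece of a remaining edge of weight $w$. Each remaining edge $e$ becomes the set $\hat e$ of its family and its piece nodes, so $|\hat e|\leq k+1$. Edges of different weights share no node. For a node $\nu$, let $y(\nu)=\sum_{\hat e\ni\nu}y_e\leq1$. For distinct nodes,
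\begin{equation}\label{eq:codeg}
\sum_{\hat e\ni\nu,\nu'}y_e\leq\delta' .
\end{equation}
For two piece nodes this follows from the previous paragraph. For a family and a piece node the sum is at most $n^{-\eps}$, and for two families it is zero.

\paragraph{Random Selection} Independently, drop each family with probability $\eps$, and sample each piece node $\nu$ with probability
\[
\theta_\nu=\frac{y(\nu)}{8r\lambda}+\frac1{4rcD_0}.
\]
At most $cD_0$ piece nodes contain a given vertex, and their values $\theta_\nu$ sum to at most $1/(2r)$.

A family is \emph{alive} if it is not dropped. A piece node is \emph{alive} if it is sampled, no other sampled piece node intersects it, and every family whose core intersects it is dropped. The cores and pieces of the alive nodes are pairwise disjoint. A piece meets at most $r$ cores, so a piece node is alive with probability at least $\theta_\nu\cdot\frac12\cdot\eps^r\geq y(\nu)$. Hence every node is alive with probability at least $(1-\eps)y(\nu)$.

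An edge $e$ is alive if all nodes of $\hat e$ are alive. Let $q_e$ be the probability of this event. The pieces and the core of $e$ are pairwise disjoint, so the event prescribes consistent outcomes for a bounded number of coins. Each outcome has probability bounded away from zero, so $q_e\geq q_0$. Put $\hat y_e=y_e/q_e$ if $e$ is alive, and $\hat y_e=0$ otherwise. Then $\mathbb{E}[\hat y_e]=y_e$. The sum $\hat y(\nu)=\sum_{\hat e\ni\nu}\hat y_e$ is zero unless $\nu$ is alive, and
\[
\mathbb{E}[\hat y(\nu)\mid\nu\text{ alive}]=\frac{y(\nu)}{\Pr[\nu\text{ alive}]}\leq1+2\eps .
\]

\paragraph{Concentration} Call two nodes \emph{close} if the events that they are alive depend on a common coin. Each node is close to at most $D_1$ nodes, including itself. Let $\hat e$ and $\hat f$ contain $\nu$. If no node of $\hat f\setminus\{\nu\}$ is close to a node of $\hat e$, then $\hat y_e$ and $\hat y_f$ are independent given that $\nu$ is alive. For fixed $e$, the other edges $f$ have total $y$-value at most $(k+1)D_1\delta'$, by \eqref{eq:codeg}. So the conditional variance of $\hat y(\nu)$ is at most $(k+1)D_1\delta'/q_0^2$. For small enough $\delta'$, Chebyshev's inequality gives
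\[
\Pr[\hat y(\nu)>1+3\eps]\leq\frac{\eps q_0}{k+1}.
\]

Reset $\hat y_e$ to zero whenever $\hat e$ contains a node with $\hat y(\nu)>1+3\eps$. Since $\hat y_e\leq y_e/q_0$, this lowers $\mathbb{E}[\hat y_e]$ by at most $\eps y_e$. So some outcome has $\sum_ew_e\hat y_e\geq(1-3\eps)Y$. In this outcome, $\hat y/(1+3\eps)$ is a fractional matching of the alive edges, and its value on any pair of nodes is at most $\delta'/q_0$. For small enough $\delta'$, Theorem~\ref{thm:kahn} applies to the edges of each weight separately. It yields node-disjoint alive edges of total weight at least
\[
\frac{(1-\eps)(1-3\eps)}{1+3\eps}\,Y\geq(1-7\eps)Y .
\]
Alive nodes occupy disjoint sets of vertices, so these edges form a matching of the input.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Lemmas~\ref{lem:unwind} and~\ref{lem:round} give $w(M)\geq(1-7\eps)G$. By Lemma~\ref{lem:dual}, the ratio is at most
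\[
1+\frac{1+\eps}{1-7\eps}\Big(\frac{s+1}{1-\eps}+\frac{8\kappa}{\eps}\Big)=(1+O(\eps))s+O_\eps(\log k).
\]
The reduction of the weights multiplies this by $1+O(\eps)$, and the space by $O(\log n)$.
\end{proof}

\end{document}
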